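\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amssymb,mathrsfs,hyperref}

\def\Z{{\bf Z}}\def\F{{\bf F}}\def\C{{\bf C}}\def\Q{{\bf Q}}\def\P{{\bf P}}
\def\A{{\mathbb A}}\def\J{{\mathbb J}}\def\G{{\mathbb G}}
\def\cO{\mathscr O}\def\cD{\mathscr D}\def\cH{\mathscr H}\def\cI{\mathscr I}
\def\cP{\mathscr P}\def\cT{\mathscr T}\def\cU{\mathscr U}\def\cZ{\mathscr Z}
\def\LG{\mathsf{LG}}
\def\bw#1{{\textstyle\bigwedge^{#1}}}
\DeclareMathOperator{\Gr}{\mathsf{Gr}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
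\newtheorem{rema}[lemm]{Remark}

\begin{document}
\title[Rational GM fourfolds with no associated K3 surface]{Rational Gushel--Mukai fourfolds with no associated K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the conjecture that a rational Gushel--Mukai fourfold has an associated K3 surface in the sense of Debarre, Iliev, and Manivel. We show that every smooth complex Gushel--Mukai fourfold of discriminant~16 is birational to a fibration in sextic del Pezzo surfaces over the plane, and that it is rational under a parity condition on its Hodge classes. This gives infinitely many 22-dimensional families whose very general members are counterexamples. It also implies that a Gushel--Mukai fourfold is rational whenever its Eisenbud--Popescu--Walter sextic has at least three automorphisms. In particular, the fourfolds attached to the Klein sextic, which were predicted to be irrational, are rational.
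\end{abstract}

\maketitle

\section{Introduction}

Smooth complex Fano fourfolds with Picard number 1, index 2, and degree 10 are called Gushel--Mukai (GM) fourfolds. They depend on 24 parameters and, as for cubic fourfolds, one would like to read off from their Hodge structures which of them are rational. Debarre, Iliev, and Manivel sorted in \cite{dim} the GM fourfolds with extra Hodge classes into divisors indexed by a discriminant~$d$. For certain values of $d$, none of them divisible by~8, the nonspecial cohomology of the fourfold is the primitive cohomology of a K3 surface, which is then said to be {\em associated} with it. The guiding conjecture in the subject is that {\em a GM fourfold is rational if and only if it has an associated K3 surface} (\cite[Conjecture~4.13]{deb}; see also \cite{hs,sta}).

The GM fourfolds of discriminant 10 or 20, and some others of discriminant 26 or 34, are known to be rational (\cite{dim,hs,sta}), and they have associated K3 surfaces. Using the theory of atoms of \cite{kkpy}, Benedetti, Manivel, and Perrin proved in \cite{bmp} that a very general GM fourfold is irrational, and that the vanishing cohomology of a rational one comes from a K3 surface when taken with rational coefficients. Fay obtained in \cite{fay} the irrationality of very general members of infinitely many divisors. For cubic fourfolds, Gu\'er\'e established in \cite{gue} a necessary condition of this kind with integral coefficients, whereas counterexamples to its sufficiency are announced in \cite{oai}. The evidence was therefore in favor of the ``only if'' half of the conjecture. We prove that this half is false (Corollaries~\ref{families} and~\ref{klein}).

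The counterexamples have discriminant 16, which means that their vanishing cohomology contains a Hodge class $\kappa$ of square~4. We show that {\em every} GM fourfold $X$ with such a class is birational to a fibration in sextic del Pezzo surfaces over $\P^2$ (Theorem~\ref{fibration}). We deduce that {\em $X$ is rational as soon as some Hodge class has odd intersection number with $\sigma_2+\kappa$}, where $\sigma_2$ is a Schubert class (Theorem~\ref{main}). This condition holds on infinitely many loci of codimension 2 in the moduli space whose very general members only have discriminants divisible by~8.

The condition is also forced by symmetry. To each GM fourfold is attached an Eisenbud--Popescu--Walter (EPW) sextic, and we prove that {\em the fourfold is rational whenever this sextic has at least three automorphisms} (Theorem~\ref{symmetric}). The case which motivated this work is that of the Klein sextic, with automorphism group $\PSL(2,\F_{11})$. Debarre and Mongardi showed in \cite{dm} that the corresponding GM threefolds are irrational. They left the case of the fourfolds open, and observed that the conjecture above predicts their irrationality (\cite[Remark~5.7]{dm}). These fourfolds turn out to be rational.

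Our criterion has several relatives for cubic fourfolds. The use of a multisection of odd degree goes back to Hassett's work \cite{has1} on discriminant~8, and fibrations in sextic del Pezzo surfaces were used for discriminant 18 in \cite{ahtv} and for discriminant 24 in~\cite{has2}. We borrow this strategy from these articles. Results on cubic fourfolds in the spirit of Theorem~\ref{symmetric} can be found in \cite{ouc,bgm}. The rational cubics obtained in these ways have associated K3 surfaces. What makes room for a different outcome here is a lattice-theoretic phenomenon found by Pertusi in \cite{pert}: the algebraic Mukai lattice of a GM fourfold with no associated K3 surface may contain a hyperbolic plane. Our examples are of this kind, so they agree with the categorical conjecture of Kuznetsov and Perry (Remark~\ref{categorical}).

The fibration is obtained by projecting from the span of a quartic scroll. However, containing one of our scrolls is a condition of codimension~2, so that a general fourfold of discriminant 16 contains none. Most of the work consists in finding, for a given fourfold of discriminant 16, another fourfold with the same EPW sextic on which the projection can be carried out. The two are then birational by a theorem of Debarre and Kuznetsov.

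Section~\ref{s2} collects the known results that we need. In Section~\ref{s3}, we study quartic scrolls and show that the periods of the GM fourfolds containing them are dense in the divisor of discriminant~16. Section~\ref{s4} contains the rationality criterion and the families of counterexamples, and Section~\ref{s5} the application to automorphisms. Appendix~\ref{app}, which is independent of the rest, settles another question from \cite{dm}: the intermediate Jacobian attached to the Klein sextic, which was conjectured to have complex multiplication, is isogenous to the tenth power of the elliptic curve with $j$-invariant $-121$.

\medskip
\noindent{\bf Notation.} Outside of the appendix, varieties are defined over $\C$ unless otherwise stated. GM fourfolds are smooth and Hodge classes are integral. The symbols $U_m$, $V_m$, $W_m$ stand for vector spaces of dimension~$m$.

\section{EPW sextics and GM fourfolds}\label{s2}

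\subsection{Lagrangians and EPW sextics}

Let $\LG^0$ be the $55$-dimensional variety of subspaces $A\subset\bw3V_6$ that are Lagrangian for the wedge product and contain no nonzero decomposable vectors. For $A\in\LG^0$, set
\begin{align*}
Y_A^{\ge\ell}&:=\{[v]\in\P(V_6)\mid \dim(A\cap(v\wedge\bw2V_6))\ge\ell\},\\
Y_{A^\bot}^{\ge\ell}&:=\{[V_5]\in\P(V_6^\vee)\mid \dim(A\cap\bw3V_5)\ge\ell\},\\
Z_A^{\ge\ell}&:=\{[U_3]\in\Gr(3,V_6)\mid \dim(A\cap(\bw2U_3\wedge V_6))\ge\ell\}.
\end{align*}
The {\em EPW sextic} $Y_A:=Y_A^{\ge1}$ and its dual $Y_{A^\bot}:=Y_{A^\bot}^{\ge1}$ are integral sextic hypersurfaces, singular exactly along the surfaces $Y_A^{\ge2}$ and $Y_{A^\bot}^{\ge2}$. The sets $Y_A^{\ge3}$ and $Z_A^{\ge4}$ are finite (\cite[Theorem~B.2]{dk1}, \cite[Theorem~2.1]{riz}). We write $Y^1_{A^\bot}$ for the smooth locus of $Y_{A^\bot}$. The group $\Aut(Y_A)$ is the stabilizer of $A$ in $\PGL(V_6)$ and is finite (\cite[Proposition~B.9]{dk1}).

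\subsection{GM fourfolds and their Lagrangians}\label{s22}

A GM fourfold $X$ determines a Lagrangian $A\in\LG^0$, up to the action of $\PGL(V_6)$, and {\em two GM fourfolds with the same Lagrangian are birational} (\cite[Corollary~4.16]{dk1}).

The {\em ordinary} GM fourfolds are described as follows. Fix a hyperplane $V_5\subset V_6$, a vector $v_6\notin V_5$, and a volume form on $V_5$. They identify $\bw3V_5$ with $\bw2V_5^\vee$ and $\bw3V_6$ with $\bw2V_5\oplus\bw2V_5^\vee$. A Lagrangian $A$ which meets $\bw3V_5$ along a line $\C\omega$ is then the same thing as a pair $(W,q)$, where $W\subset\bw2V_5$ is the hyperplane defined by the skew form $\omega$ and $q$ is a quadratic form on~$W$. We set
$$X_{A,V_5}:=\Gr(2,V_5)\cap\P(W)\cap\{q=0\}.$$
This scheme is cut out in $\P(W)$ by $q$ and the Pl\"ucker quadrics $P_v(x):=v\wedge x\wedge x$, for $v\in V_5$. It is a smooth fourfold if and only if $A\in\LG^0$ (\cite[Theorems~3.10 and~3.16]{dk1}). In that case, $\omega$ has rank~4 and the following holds.
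\begin{itemize}
\item[(L1)] The set $Y_A^{\ge3}$ has a point outside $\P(V_5)$ if and only if one of the forms $q+P_v$ has corank at least 3 on $W$ (\cite[Proposition~3.13]{dk1}).
\item[(L2)] A plane in $\Gr(2,V_5)$ is of the form $\P(v\wedge V_4)$, with $v\in V_4$, or $\P(\bw2U_3)$. Given $[v]\in\P(V_5)$, the fourfold $X_{A,V_5}$ contains a plane $\P(v\wedge V_4)$ if and only if $[v]\in Y_A^{\ge3}$. If it contains $\P(\bw2U_3)$, then $[U_3]\in Z_A^{\ge4}$ (\cite[Theorems~4.3 and~4.5]{dk2}).
\item[(L3)] The tangent hyperplane to $Y_{A^\bot}$ at $[V_5]$ consists of the hyperplanes of $V_6$ that contain the line $\Ker(\omega)\subset V_5$ (\cite[Proposition~B.3]{dk1}).
\end{itemize}
The Picard group of $X_{A,V_5}$ is generated by the hyperplane class $h$. In particular, the intersection of $X_{A,V_5}$ with any $\P^5\subset\P(W)$ has dimension at most~2.

\subsection{Periods and discriminants}\label{s23}

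We follow \cite[Sections~5 and~6]{dim}. For any GM fourfold $X$, the lattice $H^4(X,\Z)$ is unimodular of signature $(22,2)$. The Schubert classes span a primitive sublattice $\Lambda_G$ with basis $e_1:=\sigma_{1,1}$ and $e_2:=\sigma_2-\sigma_{1,1}$, and
\begin{equation}\label{numbers}
e_1^2=e_2^2=2,\qquad e_1\cdot e_2=0,\qquad h^2=2e_1+e_2,\qquad c_2(X)=3h^2+e_1.
\end{equation}
The vanishing lattice $H^4(X,\Z)_{00}:=\Lambda_G^\bot$ is isomorphic to $\Lambda:=E_8^{\oplus2}\oplus U^{\oplus2}\oplus(2)^{\oplus2}$. We denote by $\Hdg(X)\subset H^4(X,\Z)$ the positive definite lattice of Hodge classes and by $\Hdg(X)_{00}$ its intersection with the vanishing lattice. The latter is even, of rank at most~20.

We say that $X$ {\em has discriminant $d$} if there is a primitive lattice $K$ of rank 3 and discriminant $d$ with $\Lambda_G\subset K\subset\Hdg(X)$; a fourfold may have many discriminants. It {\em has an associated K3 surface} if, for some such $K$, the Hodge structure $K^\bot$ is isometric, up to sign and Tate twist, to the primitive cohomology of a pseudo-polarized K3 surface.

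Fix a model for the lattice $H^4(X,\Z)$ with its two classes $e_1$, $e_2$. A {\em marking} is an isometry onto this model that respects these classes. The group $\Gamma$ of isometries that fix $e_1$ and $e_2$ is also the group of isometries of $\Lambda$ that are trivial on its discriminant group. It acts properly discontinuously on
$$\Omega:=\{[x]\in\P(\Lambda\otimes\C)\mid x\cdot x=0,\ x\cdot\bar x<0\},$$
and $H^{3,1}(X)$ defines the {\em period point} of $X$ in the quasi-projective variety $\cD:=\Gamma\backslash\Omega$, of dimension~20. The fourfold $X$ has discriminant 16 if and only if this point lies on a certain irreducible hypersurface $\cD_{16}$, and the lattice $K$ is then $\Lambda_G\oplus\Z\kappa$, with $\kappa^2=4$ (\cite[Proposition~6.2 and Corollary~6.3]{dim}). We will use the following results.
\begin{itemize}
\item[(P1)] The period point of $X$ only depends on its Lagrangian. The resulting map $\wp\colon\LG^0\to\cD$ induces an open embedding of the geometric quotient $\LG^0/\PGL(V_6)$ into $\cD$ (\cite[Proposition~5.27]{dk2}, \cite[Theorem~1.3]{og}).
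\item[(P2)] No GM fourfold has discriminant 2, 4, or 8 (\cite[Theorem~1.3]{og}; see also \cite[Section~4]{deb}).
\item[(P3)] Every GM fourfold of discriminant 10 is rational (\cite[Section~7]{dim}, together with \cite{dk1,kt}; see also \cite[Theorem~1.11]{sta}).
\item[(P4)] Every class in $\Hdg(X)$ is the class of an algebraic cycle with integral coefficients (\cite[Corollary~1.2]{per}).
\end{itemize}
By (P1), the locus $\LG_{16}:=\wp^{-1}(\cD_{16})$ is irreducible of dimension 54 (we will see that it is nonempty). By (P2), the lattice $\Hdg(X)_{00}$ contains no classes of square~2 and, if $\kappa\in\Hdg(X)_{00}$ has square 4, the lattice $\Lambda_G\oplus\Z\kappa$ is primitive. Thus, $X$ has discriminant 16 if and only if such a class $\kappa$ exists.

\subsection{Surfaces of small degree}

\begin{lemm}\label{small}
Let $X=X_{A,V_5}$ be an ordinary GM fourfold that does not have discriminant~$10$.
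\begin{itemize}
\item[\rm(1)] The set $Y_A^{\ge3}$ is empty.
\item[\rm(2)] The class of any quadric surface in $X$ belongs to $\Lambda_G$.
\item[\rm(3)] If $S\subset X$ is a complete intersection of two quadrics in a $\P^4$, then $[S]^2=[S]\cdot e_1$.
\end{itemize}
\end{lemm}

\begin{proof}
In any ordinary GM fourfold, let $S$ be a surface of degree $\delta$ which is a complete intersection in its span, and set $b:=[S]\cdot e_1$. By~\eqref{numbers}, the Gram determinant of $(e_1,e_2,[S])$ is
$$\Delta=4[S]^2-2b^2-2(\delta-2b)^2.$$
The surface $S$ is regularly embedded, so $[S]^2$ is the second Chern class of its normal bundle. The total Chern class of this bundle is the quotient of $1+2h+(3h^2+e_1)$ by that of the virtual tangent bundle of $S$. For a plane, a quadric, and an intersection of two quadrics, the latter is respectively $1+3h+3h^2$, $1+2h+2h^2$, and $1+h+2h^2$. We obtain $[S]^2=b+3$, $b+2$, and $b$ respectively. This proves~(3).

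For a quadric, we get $\Delta=10b(2-b)$. As $\Delta\ge0$, it is 0 or 10. Since 10 is squarefree, the second value would give a primitive lattice of discriminant 10. This proves~(2).

Finally, assume $[v]\in Y_A^{\ge3}$. The hyperplane section of $Y_{A^\bot}$ defined by $v$ has dimension~3, so there is $[V_5']\in Y^1_{A^\bot}$ with $v\in V'_5$. By (L2), the fourfold $X_{A,V_5'}$ contains a plane $\P(v\wedge V_4)$, for which $b=0$ and $\Delta=10$. By (P1), $X$ also has discriminant 10, a contradiction.
\end{proof}

\section{GM fourfolds containing a quartic scroll}\label{s3}

\subsection{Projection from a quartic surface}

An integral surface of degree 4 that spans a $\P^5$ is a smooth rational normal scroll, a Veronese surface, or a cone over a rational normal quartic curve. In all cases, its ideal is generated by 6 linearly independent quadrics (\cite{eh}).

\begin{prop}\label{projection}
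Let $X=X_{A,V_5}$ be an ordinary GM fourfold that contains no planes and does not have discriminant $10$. Let $T\subset X$ be a smooth irreducible surface of degree $4$ that spans a $\P^5$, with $[T]\notin\Lambda_G$. The projection from this $\P^5$ induces a morphism $\widetilde X\to\P^2$ on the blowup $\widetilde X$ of $X$ along~$T$. Its general fiber is a smooth sextic del Pezzo surface whose image in $X$ has class $h^2-[T]$.
\end{prop}

\begin{proof}
Let $\P(W_6)$ be the span of $T$. We first prove the equality of schemes $X\cap\P(W_6)=T$. Since $X$ and $T$ are both defined by 6-dimensional spaces of quadrics, it is enough to show that no nonzero quadric containing $X$ vanishes on~$W_6$.

A quadratic form on the 9-dimensional space $W$ that vanishes on $W_6$ has corank at least~3. By (L1) and Lemma~\ref{small}(1), it cannot be one of the forms $q+P_v$.

Assume now that $P_v$ vanishes on $W_6$, with $v\ne0$. This form is the pullback of the Pl\"ucker form on $\bw2(V_5/\C v)$. Its maximal isotropic subspaces in $\bw2V_5$ are therefore the 7-dimensional spaces
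$$(v\wedge V_5)+\bw2V_4\quad(v\in V_4)\qquad\text{and}\qquad V_2\wedge V_5\quad(v\in V_2).$$
If $W_6$ is in a space of the first kind, $T$ lies in $\P(v\wedge V_5)$ or in $\Gr(2,V_4)\cap\P(W)$. Since $\omega$ has rank 4, it is nonzero on $\bw2V_4$, so $T$ spans at most a $\P^4$, which is absurd. If $W_6\subset V_2\wedge V_5$, we have $W_6=W\cap(V_2\wedge V_5)$, again because $\omega$ has rank~4. The scheme $X\cap\P(W_6)$, which has dimension 2, is then the intersection of $X$ with the Schubert variety of lines meeting $\P(V_2)$. It follows that $\sigma_2-[T]$ is the class of an effective cycle of degree $6-4=2$. As $X$ contains no planes, this cycle is a quadric surface, and Lemma~\ref{small}(2) gives $[T]\in\Lambda_G$, a contradiction.

Let $E\subset\widetilde X$ be the exceptional divisor. By what we just proved, $|h-E|$ defines a morphism to $\P^2$, and $\widetilde X$ embeds into $X\times\P^2$. The pushforward of $(h-E)^2$ to $X$ is $h^2-[T]$, which has degree~6, so the morphism is surjective. A general fiber $F$ is a smooth surface embedded in~$X$. Since $K_{\widetilde X}=-h-(h-E)$, we have $K_F=-h\vert_F$. The components of $F$ are thus del Pezzo surfaces with very ample anticanonical class. If $F$ were disconnected, it would consist of two cubic surfaces, each spanning a $\P^3$. As $X$ is an intersection of quadrics, it would contain these spaces, which is impossible.
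\end{proof}

\subsection{Quartic scrolls in the Grassmannian}

Choose a decomposition $V_5=V_2\oplus V_3$ and a smooth conic $C\subset\P(V_3)$. The lines joining $\P(V_2)$ to $\P(V_3)$ form the Segre threefold
$$\Sigma:=\Gr(2,V_5)\cap\P(V_2\otimes V_3)=\P(V_2)\times\P(V_3).$$
We call $T:=\P(V_2)\times C\subset\Sigma$ a {\em split scroll}. It is the surface $\P^1\times\P^1$ embedded by the complete linear system $|\cO(1,2)|$. Split scrolls form a single $\GL(V_5)$-orbit, of dimension $6+6+5=17$.

\begin{lemm}\label{split}
Let $T$ be a split scroll. The Hilbert scheme of $\Gr(2,V_5)$ is smooth of dimension $19$ at $[T]$. Let $(W,q)$ be general among the pairs for which $X:=\Gr(2,V_5)\cap\P(W)\cap\{q=0\}$ contains~$T$. Then,
\begin{itemize}
\item[\rm(1)] $X$ is a smooth fourfold and $\Ker(\omega)\subset V_3$;
\item[\rm(2)] $X\cap\Sigma=T\cup\P(v_1\otimes V_3)\cup\P(v_2\otimes V_3)$ for some basis $(v_1,v_2)$ of $V_2$;
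\item[\rm(3)] $H^0(T,N_{T/X})=0$;
\item[\rm(4)] $[T]=e_1+\kappa$, where $\kappa\in\Hdg(X)_{00}$ and $\kappa^2=4$.
\end{itemize}
\end{lemm}

\begin{proof}
On $\Sigma$, the tautological subbundle is a sum $L_1\oplus L_2$, with $L_1\subset V_2\otimes\cO$ and $L_2\subset V_3\otimes\cO$. The tangent bundle of the Grassmannian therefore restricts to
$$\cT_\Sigma\oplus\Hom(L_1,V_3/L_2)\oplus\Hom(L_2,V_2/L_1).$$
On $T$, we have $L_1=\cO(-1,0)$, $L_2=\cO(0,-2)$, and $V_3/L_2\simeq\cO(0,1)^{\oplus2}$, so that
\begin{equation}\label{normal}
N_{T/\Gr(2,V_5)}\simeq\cO(0,4)\oplus\cO(1,1)^{\oplus2}\oplus\cO(1,2),
\end{equation}
where the first summand is $N_{T/\Sigma}$. This bundle has $h^0=19$ and $h^1=0$, whence the first assertion.

The skew forms that vanish on $T$ are the sums $\omega=\omega_2+\omega_3$, with $\omega_i\in\bw2V_i^\vee$. When both terms are nonzero, $\omega$ has rank~4, its kernel lies in $V_3$, and the fivefold $M:=\Gr(2,V_5)\cap\P(W)$ is smooth. Since $\omega_2\ne0$, the differential of $\omega$ maps the last summand of~\eqref{normal} isomorphically onto $\cO(1,2)$. Hence $N_{T/M}\simeq\cO(0,4)\oplus\cO(1,1)^{\oplus2}$.

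The surface $T$ is cut out by quadrics. By Bertini's theorem, $X$ is smooth outside of $T$. The differentials of these quadrics generate the rank-3 bundle $N_{T/M}^\vee(2h)$ on the surface $T$, so $dq$ vanishes nowhere on $T$. This proves (1) and gives an exact sequence
\begin{equation}\label{normalX}
0\longrightarrow N_{T/X}\longrightarrow\cO(0,4)\oplus\cO(1,1)^{\oplus2}\xrightarrow{\ (f,g_1,g_2)\ }\cO(2,4)\longrightarrow0.
\end{equation}
Here, $f\in H^0(\cO(2,0))$ is the quotient of $q\vert_\Sigma$ by the equation of $C$. It is a general binary quadratic form, and its two roots give~(2).

Let $(s,s_1,s_2)$ be a section of $N_{T/X}$. On each of the two conics $\{[v_i]\}\times C$ where $f$ vanishes, we have $g_1s_1+g_2s_2=0$, where $g_1,g_2$ are binary cubics with no common zeros and $s_1,s_2$ are linear forms. Thus $s_1$ and $s_2$ vanish on both conics. Being sections of $\cO(1,1)$, they are zero, and so is $s$. This proves~(3).

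Finally, \eqref{normalX} gives $[T]^2=c_2(N_{T/X})=6$. We also have $[T]\cdot e_1=c_2(L_1\oplus L_2)=2$ and $[T]\cdot h^2=4$, hence $[T]\cdot e_2=0$. This proves~(4).
\end{proof}

Consider the unique component of the Hilbert scheme of $\Gr(2,V_5)$ that contains the split scrolls. Let $\cH(V_5)$ be its open subset that parametrizes copies of $\P^1\times\P^1$ embedded by the complete linear system $|\cO(1,2)|$, and set
$$\cP:=\{(V_5,T,A)\mid A\in\LG^0,\ [V_5]\in Y^1_{A^\bot},\ [T]\in\cH(V_5),\ T\subset X_{A,V_5}\}.$$
Given $V_5$ and $T$, the hyperplane $W$ varies in a $\P^3$ and $q$ varies in a vector space of dimension $45-15=30$. By Lemma~\ref{split}, the variety $\cP$ is therefore nonempty and irreducible, of dimension
$$5+19+3+30=57.$$
Since intersection numbers are constant on $\cP$, item (4) of the lemma holds at all its points. In particular, the projection of $\cP$ to $\LG^0$ takes its values in~$\LG_{16}$.

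\subsection{The Lagrangians of the fourfolds containing a scroll}

We now prove that this projection dominates $\LG_{16}$. The idea is to compare $\cP$ with the locus of split scrolls, whose image already has codimension at most~2 in $\LG^0$. The next lemma will allow us to tell the two images apart.

\begin{lemm}\label{corank}
For $(V_5,T,A)$ general in $\cP$, one has $Y_A^{\ge3}\subset\P(V_5)$.
\end{lemm}

\begin{proof}
Fix $V_5$, $T$, and $W$. We claim that, in the 30-dimensional space of quadratic forms on $W$ that vanish on $T$, those of corank at least 3 form a subset of dimension at most~24. The sums of such a form and a Pl\"ucker quadric then depend on at most 29 parameters, and the lemma follows from~(L1).

In suitable coordinates on its span $\P(W_6)$, the scroll $T$ is defined by the $2\times2$ minors of
$$\begin{pmatrix}x_0&x_1&y_0&y_1\\x_1&x_2&y_1&y_2\end{pmatrix}.$$
Let $I$ be the 6-dimensional space that they span. Its nonzero elements have corank at most~3, because $T$ is irreducible and spans $\P(W_6)$. The degenerate elements form a subset of dimension~5, since $I$ contains $x_0x_2-x_1^2+y_0y_2-y_1^2$. The elements of corank 3 form a subset of dimension at most~3, since all nonzero elements of the 3-dimensional subspace of $I$ spanned by the $x_iy_j-x_jy_i$ have rank~4. Consequently, the pairs $(q_0,J)$, where $q_0\in I$ is nonzero and $J$ is a subspace of $\Ker(q_0)$, depend on at most 6 parameters.

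The forms $q$ with $q\vert_{W_6}=0$ make up a space of dimension 24. For the others, we count pairs $(q,U_3)$ with $U_3\subset\Ker(q)$. Set $q_0:=q\vert_{W_6}$ and $J:=U_3\cap W_6\subset\Ker(q_0)$, and let $j:=\dim(J)$. Given $(q_0,J)$, the space $U_3$ depends on $6(3-j)$ parameters. The form $q$ is then a form on the 6-dimensional space $W/U_3$ with prescribed restriction to $W_6/J$, so it depends on $21-\binom{7-j}2$ parameters. For $j=0,1,2,3$, the sum of these two numbers is $18,18,17,15$ respectively. The total is at most $6+18=24$, as claimed.
\end{proof}

For $A\in\LG_{16}$, let $R_A\subset Y^1_{A^\bot}$ be the constructible set of all $[V_5]$ such that $X_{A,V_5}$ contains a scroll from $\cH(V_5)$.

\begin{prop}\label{dominant}
There is a dense open $\PGL(V_6)$-invariant subset $\cU\subset\LG_{16}$ such that $\dim(R_A)=3$ for all $A\in\cU$.
\end{prop}

\begin{proof}
Let $\cI$ be the image of $\cP$ in $\P(V_6^\vee)\times\LG^0$ and let $\cZ$ be the closure of its image in $\LG_{16}$. By Lemma~\ref{split}(3), some fiber of $\cP\to\cI$ has an isolated point, so $\dim(\cI)=57$. Since $\LG_{16}$ is irreducible of dimension 54 and the sets $R_A$ are the fibers of $\cI\to\LG_{16}$, it suffices to prove $\dim(\cZ)\ge54$.

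Let $\cP_0\subset\cP$ be the locus where $T$ is split and the conclusions of Lemma~\ref{split} hold. It has dimension $5+17+3+30=55$. We show that the fibers of $\cP_0\to\LG^0$ have dimension at most~2. Fix~$A$. By (L2), the points $[v_1]$ and $[v_2]$ of Lemma~\ref{split}(2) belong to the finite set $Y_A^{\ge3}$, so we may fix them as well. They span $V_2$, and $[V_5]$ lies in the intersection of $Y^1_{A^\bot}$ with the 3-space $\P(V_2^\bot)$. Since $\Ker(\omega)\not\subset V_2$, this intersection is transverse at $[V_5]$ by (L3). Hence $[V_5]$ depends on at most 2 parameters. Once $V_5$ is chosen, the two planes
$$\P(v_i\otimes V_3)=\P(W\cap(v_i\wedge V_5))$$
are determined. So are their span $\P(V_2\otimes V_3)$ and, by Lemma~\ref{split}(2), the scroll~$T$.

The image of $\cP_0$ in $\cZ$ therefore has dimension at least~53. Assume $\dim(\cZ)=53$. As $\cZ$ is irreducible, this image is dense, and the closed condition $Y_A^{\ge3}\ne\varnothing$ holds for all $A\in\cZ$. By Lemma~\ref{corank}, for $(V_5,A)$ general in $\cI$, the hyperplane $\P(V_5)$ then passes through a point of the finite set $Y_A^{\ge3}$. For given $A$, this confines $[V_5]$ to finitely many hyperplane sections of $Y_{A^\bot}$, which have dimension~3. We obtain $\dim(\cI)\le53+3$, a contradiction.
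\end{proof}

\section{Rational GM fourfolds}\label{s4}

\subsection{Fibrations in sextic del Pezzo surfaces}

Proposition~\ref{dominant} only concerns general Lagrangians, whereas those that interest us are very special. We reach them by a limit argument, in which we use the three parameters available for $V_5$ to keep the scroll from breaking. We also keep track of the class $\kappa$, because a fourfold may have many vanishing Hodge classes of square~4.

\begin{theo}\label{fibration}
Every GM fourfold $X$ of discriminant $16$ is birational to a fibration in sextic del Pezzo surfaces over~$\P^2$.

More precisely, assume that $X$ does not have discriminant $10$ and let $\kappa\in\Hdg(X)_{00}$ be a class of square~$4$. There exist an ordinary GM fourfold $X'$ with the same Lagrangian as $X$ and a surface $T\subset X'$ that satisfy the hypotheses of Proposition~{\rm\ref{projection}}, and a Hodge isometry
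$$\gamma\colon H^4(X,\Z)\longrightarrow H^4(X',\Z)$$
that respects $e_1$ and $e_2$, such that $[T]=e_1\pm\gamma(\kappa)$.
\end{theo}

\begin{proof}
If $X$ has discriminant 10, it is rational by (P3) and the first statement is trivial. Otherwise, the first statement follows from the second and Proposition~\ref{projection}, since $X$ and $X'$ are birational. Let us prove the second.

\smallskip
\noindent{\em Step 1: construction of $X'$.}
Let $A$ be the Lagrangian of $X$. Choose a marking of $X$ and let $x\in\Omega\cap\kappa^\bot$ be its period. Take a sequence $(x_n)$ of very general points of $\Omega\cap\kappa^\bot$ that converges to $x$. We then have $x_n^\bot\cap\Lambda=\Z\kappa$, and the image of $x_n$ in $\cD_{16}$ lies in $\wp(\cU)$. By (P1), the map $\wp$ is open and its fibers are orbits, so these images are the period points of Lagrangians $A_n\in\cU$ that converge to~$A$.

Let $B\subset\P(V_6^\vee)$ be the union of the surface $Y_{A^\bot}^{\ge2}$ and of the finitely many planes $\P(U_3^\bot)$, for $[U_3]\in Z_A^{\ge4}$. A very general plane $\Pi\subset\P(V_6^\vee)$ is disjoint from $B$ and, by Proposition~\ref{dominant}, meets all the sets $R_{A_n}$. Pick $[V_{5,n}]\in\Pi\cap R_{A_n}$. After passing to a subsequence, these points converge to a point $[V_5]\in\Pi\cap Y_{A^\bot}$. Since $[V_5]\notin B$, the scheme $X':=X_{A,V_5}$ is an ordinary GM fourfold. It does not have discriminant 10, by (P1), and it contains no planes, by (L2), Lemma~\ref{small}(1), and the choice of~$B$.

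\smallskip
\noindent{\em Step 2: the limit of the scrolls and its class.}
The fourfolds $X_n':=X_{A_n,V_{5,n}}$ converge to $X'$ in a smooth family of subvarieties of $\P(\bw2V_6)$, and each contains a scroll $T_n$ from $\cH(V_{5,n})$. By properness of the Hilbert scheme, we may assume that the $T_n$ converge to a subscheme of $X'$. Let $T$ be its associated 2-cycle, which has degree~4. A marking of $X'$ induces markings of the $X'_n$ for $n\gg0$, for which $[T_n]=[T]$. Hence $[T]=e_1+\kappa'$, with $\kappa'\in\Lambda$ of square~4.

The periods $x'_n\in\Omega$ of the marked fourfolds $X'_n$ converge to the period $x'$ of $X'$. By (P1), we have $x_n'=\gamma_n(x_n)$ for some $\gamma_n\in\Gamma$. Since the action of $\Gamma$ is properly discontinuous, we may assume that $\gamma_n=\gamma$ is independent of~$n$. Then $x'=\gamma(x)$, so $\gamma$ is a Hodge isometry. Moreover, $\gamma^{-1}(\kappa')$ is orthogonal to $x_n$, hence equal to~$\pm\kappa$.

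\smallskip
\noindent{\em Step 3: the cycle $T$ is a smooth surface that spans a $\P^5$.}
No component of $T$ is a plane. Since $[T]\notin\Lambda_G$, Lemma~\ref{small}(2) shows that $T$ is not a sum of two (possibly equal) quadrics. It is therefore an integral surface of degree 4, and its span has dimension 3, 4, or~5.

If the span were a $\P^3$, it would be contained in every quadric containing $T$, hence in $X'$, which is impossible. Assume that it is a $\P^4$. Since $X'\cap\P^4$ has dimension 2, two general quadrics containing $X'$ cut out in this $\P^4$ a surface of degree~4, which must be $T$. Lemma~\ref{small}(3) then gives $[T]^2=[T]\cdot e_1$, whereas these numbers are 6 and~2. So $T$ spans a $\P^5$. It is not a cone over a rational normal quartic, because its Zariski tangent space at the vertex would have dimension $5>\dim(X')$. It is thus smooth.
\end{proof}

\subsection{The rationality criterion}

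A smooth sextic del Pezzo surface over a field $k$ of characteristic 0 is $k$-rational if it carries a zero-cycle of degree~1 (see \cite{ahtv}). Indeed, the complement of its six lines is a torsor under a 2-dimensional torus. The zero-cycle can be moved into this torsor, which is then trivial by restriction and corestriction, and 2-dimensional tori are rational by a theorem of Voskresenski\u\i.

\begin{theo}\label{main}
Let $X$ be a GM fourfold. Assume that there are classes $\kappa\in\Hdg(X)_{00}$ and $z\in\Hdg(X)$ such that
$$\kappa^2=4\qquad\text{and}\qquad z\cdot(\sigma_2+\kappa)\equiv1\pmod2.$$
Then $X$ is rational.
\end{theo}

\begin{proof}
By (P3), we may assume that $X$ does not have discriminant~10. Let $X'$, $T$, and $\gamma$ be as in Theorem~\ref{fibration}. By Proposition~\ref{projection}, the blowup of $X'$ along $T$ is fibered over $\P^2$. The generic fiber $F_\eta$ is a smooth sextic del Pezzo surface over $\C(\P^2)$, and the class in $X'$ of a general fiber is
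$$h^2-[T]=\gamma(\sigma_2\mp\kappa).$$
By (P4), the classes $e_1$ and $\gamma(z)$ are algebraic. Pulling back cycles that represent them to the blowup and restricting to $F_\eta$, we get zero-cycles of respective degrees $e_1\cdot(\sigma_2\mp\kappa)=2$ and $z\cdot(\sigma_2\mp\kappa)$. The second degree is odd, so $F_\eta$ has a zero-cycle of degree 1 and is rational over $\C(\P^2)$. Therefore, $X'$ is rational, and so is $X$, which is birational to it.
\end{proof}

When $z$ is in $\Hdg(X)_{00}$, the parity condition just says that $z\cdot\kappa$ is odd.

\subsection{Families with no associated K3 surface}

\begin{lemm}\label{noK3}
Let $X$ be a GM fourfold such that the lattice $\Hdg(X)_{00}$ has odd discriminant. All discriminants of $X$ are then divisible by $8$, and $X$ has no associated K3 surface.
\end{lemm}

\begin{proof}
The quotient of $\Hdg(X)$ by $\Lambda_G\oplus\Hdg(X)_{00}$ embeds into the discriminant groups of both summands. These have coprime orders, so the quotient is trivial. Any primitive rank-3 lattice $K$ with $\Lambda_G\subset K\subset\Hdg(X)$ is thus of the form $\Lambda_G\oplus\Z y$, where $y^2$ is even. Its discriminant is $4y^2$. Its discriminant group, which is isomorphic to that of $K^\bot$, is not cyclic, unlike the discriminant group of the primitive cohomology of a K3 surface.
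\end{proof}

\begin{coro}\label{families}
For all but finitely many positive integers $n$, there is a family of rational GM fourfolds, depending on $22$ moduli, whose very general member $X$ satisfies
$$\Hdg(X)_{00}\simeq K_n:=\begin{pmatrix}4&1\\1&2n\end{pmatrix}$$
and has no associated K3 surface. The period points of these fourfolds are Zariski dense in~$\cD_{16}$.
\end{coro}

\begin{proof}
Let $(u_1,u_2)$ and $(u_1',u_2')$ be standard bases of the two hyperbolic planes in $\Lambda$. The vectors $\kappa:=u_1+2u_2$ and $z_n:=u_2+u'_1+nu'_2$ span a primitive copy of $K_n$. The image in $\cD$ of $\Omega\cap K_n^\bot$ is an algebraic hypersurface in $\cD_{16}$. At a very general point of any of its components, the lattice of vanishing Hodge classes is $K_n$. Since $K_n$ has discriminant $8n-1$, no two of these hypersurfaces have a common component. All but finitely many of them therefore meet the dense open subset $\wp(\LG_{16})$ of $\cD_{16}$, and their union is Zariski dense.

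Each of these 18-dimensional families of period points gives a 22-dimensional family of fourfolds $X_{A,V_5}$, with $[V_5]\in Y^1_{A^\bot}$. All of them are rational by Theorem~\ref{main}, and Lemma~\ref{noK3} applies to the very general ones.
\end{proof}

\begin{rema}\label{categorical}
Kuznetsov and Perry conjectured in \cite{kp} that the K3 category of a rational GM fourfold is the derived category of a K3 surface. This holds for the fourfolds of the corollary. Indeed, the Mukai lattice of that category contains orthogonal algebraic classes $\lambda_1,\lambda_2$ of square~2 whose orthogonal complement is $H^4(X,\Z)_{00}$ with the opposite form (\cite{pert}). The class $\lambda_1+\lambda_2+\kappa$ is isotropic and has product $-1$ with $z_n$. The algebraic Mukai lattice thus contains a hyperbolic plane, which implies the assertion by \cite{ppz}. The examples show that, of the two proposed necessary conditions for rationality, only the categorical one can be correct.
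\end{rema}

\section{GM fourfolds with symmetries}\label{s5}

\subsection{Isometries of the middle cohomology}

Let $X$ be a GM fourfold. We call an isometry $g$ of $H^4(X,\Z)$ {\em symplectic} if it acts trivially on $\Lambda_G$ and on $H^{3,1}(X)$. The orthogonal complement $S_g$ of its invariant lattice is then contained in $\Hdg(X)_{00}$, and it contains $x-g(x)$ for all $x\in H^4(X,\Z)$.

\begin{lemm}\label{moving}
Let $g$ be a symplectic isometry of $H^4(X,\Z)$. If there is a class $\kappa\in\Hdg(X)_{00}$ of square $4$ such that $g(\kappa)\ne\pm\kappa$, the fourfold $X$ is rational.
\end{lemm}

\begin{proof}
The class $y:=\kappa-g^{-1}(\kappa)$ satisfies $0<y^2<16$. If it were divisible by 2, the class $y/2$ of the even lattice $\Hdg(X)_{00}$ would have square~2, contradicting (P2). Since $H^4(X,\Z)$ is unimodular, there is therefore a class $x$ with $x\cdot y$ odd. The class $z:=x-g(x)$ is in $\Hdg(X)_{00}$ and $z\cdot\kappa=x\cdot y$, so Theorem~\ref{main} applies.
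\end{proof}

\subsection{Rationality}

\begin{theo}\label{symmetric}
A GM fourfold whose EPW sextic has at least three automorphisms is rational. In particular, an ordinary GM fourfold with at least three automorphisms is rational.
\end{theo}

\begin{proof}
The automorphism group of $X_{A,V_5}$ is the stabilizer of $V_5$ in $\Aut(Y_A)$ (see \cite[Section~2.2]{dm}), so it is enough to prove the first statement.

Let $X$ be the fourfold and $A$ its Lagrangian. By (P3), (P1), and Lemma~\ref{small}(1), we may assume $Y_A^{\ge3}=\varnothing$. O'Grady's double cover $\widetilde Y_A$ of $Y_A$ is then a smooth polarized hyperk\"ahler fourfold of K3$^{[2]}$-type. The group $G:=\Aut(Y_A)$ acts on it by symplectic automorphisms that fix the polarization. The induced action on the primitive lattice $H^2(\widetilde Y_A,\Z)_0$ is faithful, and it is trivial on the discriminant group (see \cite[Proposition~A.2 and Sections~A.2 and~A.3]{dm}). This lattice is Hodge isometric to $H^4(X,\Z)_{00}$, up to sign and Tate twist (\cite[Theorem~5.1]{dk2}). It follows that $G$ acts faithfully on $H^4(X,\Z)$ by symplectic isometries. We look for $g$ and $\kappa$ as in Lemma~\ref{moving}.

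Assume first that $G$ contains an element $g$ of odd prime order $p$. It has no eigenvalues $\pm1$ on $S_g$, so any class of square 4 in $S_g$ will do. As $S_g$ is even, with no classes of square 2, we only need to show that its minimum is less than~6. The dual lattice $S_g^\vee$ is a torsion-free module, of some rank $m\ge1$, over the ring of integers of the $p$-th cyclotomic field, and $S_g$ has rank $r=(p-1)m\le20$. Since $H^4(X,\Z)$ is unimodular, it projects onto $S_g^\vee$, hence $(1-g)S_g^\vee\subset S_g$. The discriminant group of $S_g$ is therefore $(\Z/p\Z)^a$, with $a\le m$. It is also the discriminant group of the invariant lattice, so $a\le24-r$. By Blichfeldt's inequality (\cite{bli}), the minimum of $S_g$ is at most
$$\beta_r\,p^{a/r},\qquad\text{where}\quad\beta_r:=\frac2\pi\Bigl(\bigl(\tfrac r2+1\bigr)!\Bigr)^{2/r}.$$
If $r\le18$, we have $\beta_r\le\beta_{18}<3.42$ and $p^{a/r}\le p^{1/(p-1)}\le\sqrt3$, and the product is less than~6. If $r=20$, then $p\in\{3,5,11\}$ and $p^a\le\max(3^4,5^4,11^2)=625$. The product is again less than 6, because $\beta_{20}<3.67$ and $625^{1/20}<1.4$.

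Otherwise, $G$ is a 2-group, so it contains a subgroup $G'$ of order~4. For every involution $s\in G$, the lattice $S_s$ is isomorphic to $E_8(2)$ by \cite{mon}; its classes of square 4 form a root system of type $E_8$. If $G'$ is cyclic, generated by $g$, any class $\kappa\in S_{g^2}$ of square 4 satisfies $g^2(\kappa)=-\kappa$, hence $g(\kappa)\ne\pm\kappa$. If $G'$ is generated by two involutions $s$ and $g$, the multiplicities in $H^4(X,\Q)$ of its three nontrivial characters have pairwise sums 8, so they are all equal to~4. Thus, $g$ has two nonzero orthogonal eigenspaces in $S_s\otimes\Q$. The root system $E_8$, being irreducible, is not contained in their union. This gives the required class~$\kappa$.
\end{proof}

The theorem applies for instance to the two EPW sextics with an action of the alternating group $\mathfrak A_7$ constructed in \cite{bw}. It also applies to the Klein Lagrangian $\A$ of \cite[Section~3]{dm}, whose sextic has 660 automorphisms, and this gives explicit counterexamples.

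\begin{coro}\label{klein}
All GM fourfolds with Lagrangian $\A$ are rational, and none of them has an associated K3 surface.
\end{coro}

\begin{proof}
The first statement follows from Theorem~\ref{symmetric}. The second is due to Debarre and Mongardi (\cite[Proposition~A.5]{dm}): the lattice $\Hdg(X)_{00}$ has discriminant $11^2$ (\cite[Corollary~A.4]{dm}), so Lemma~\ref{noK3} applies.
\end{proof}

\begin{rema}
The proof of Theorem~\ref{symmetric} gives nothing for a group of order 2, because all products in $E_8(2)$ are even. We do not decide here whether these fourfolds are rational.
\end{rema}

\appendix
\section{The intermediate Jacobian of the Klein GM varieties}\label{app}

Set $\G:=\PSL(2,\F_{11})$. We use the following results from \cite[Sections~3.1, 4.2, and~5]{dm}. Let $X\subset\Gr(2,5)$ be the fivefold defined over $\Q$ by
$$x_{12}x_{13}+x_{23}x_{24}+x_{34}x_{35}-x_{45}x_{14}+x_{15}x_{25}=0.$$
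It is smooth and $\Aut(X_\C)=\G$. A generator $a$ of the diagonal subgroup of $\G$ permutes the five basis vectors cyclically, and $c:=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ acts diagonally with eigenvalues $\zeta,\zeta^4,\zeta^5,\zeta^9,\zeta^3$, where $\zeta:=e^{2\pi i/11}$. The intermediate Jacobian $\J$ of $X$ is also that of all GM threefolds with Lagrangian $\A$. The group $\G$ acts on its tangent space by the irreducible 10-dimensional representation whose character takes the values $-1,0,1,1,-2$ on elements of order $11,5,6,3,2$ respectively.

It is shown in \cite[Proposition~5.8]{dm} that $\J$ is isogenous to a power of an elliptic curve, and conjectured there that this curve has complex multiplication by $\Q(\sqrt{-11})$. We identify its isogeny class by counting points modulo~11.

\begin{theo}
The abelian variety $\J$ is isogenous to the tenth power of the elliptic curve with $j$-invariant $-121$. In particular, it does not have complex multiplication.
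\end{theo}

\begin{proof}
{\em Step 1: descent to $\Q$} (a special case of the results of \cite{acv}). By \cite{dk3}, the space $H^5(X_\C,\Q)$ is the image of the first homology of a curve under an algebraic correspondence. Specializing to $\overline\Q$ and taking the union of the conjugates, we get a curve $C$ over $\Q$, possibly not geometrically connected, and a Galois-equivariant surjection from the rational Tate module $V_\ell(\Jac(C))$ onto $H^5(X_{\overline\Q},\Q_\ell(3))$. Its kernel is the Tate module of an abelian subvariety, which is therefore defined over~$\Q$. The quotient $J$ is an abelian variety over $\Q$, isogenous over $\C$ to $\J$, with $V_\ell(J)\simeq H^5(X_{\overline\Q},\Q_\ell(3))$. The group $\G$ acts on $J_{\overline\Q}$ by quasi-isogenies, compatibly with the Galois action.

Let $\chi\colon\Gal(\overline\Q/\Q)\to\F_{11}^\times$ be the cyclotomic character. An element $\sigma$ of the Galois group acts on $\G=\Aut(X_{\overline\Q})$, fixing $a$ and taking $c$ to $c^{\chi(\sigma)}$. Since $\Aut(\G)=\PGL(2,\F_{11})$, it acts as conjugation by $t_\sigma:=\left(\begin{smallmatrix}\chi(\sigma)&0\\0&1\end{smallmatrix}\right)$.

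The representation of $\G$ above extends to the cuspidal representation of $\PGL(2,\F_{11})$ attached to a character of order 3 of $\F_{121}^\times/\F_{11}^\times$. This extension is defined over $\Q$: its character is rational and its restriction to a Borel subgroup is absolutely irreducible and defined over~$\Q$. Let $L$ be an invariant lattice in it, on which we let $\sigma$ act as $t_\sigma$. The twist $\Hom(L,J)$ of $J^{10}$ is an abelian variety over $\Q$, and its idempotent $\frac1{660}\sum_{g\in\G}g$ is Galois-invariant. By Schur's lemma, the image of a multiple of this idempotent is an elliptic curve $E$ over $\Q$, and evaluation gives an isogeny $L\otimes E\to J$. Hence $\J$ is isogenous to $E_\C^{10}$, and
\begin{equation}\label{tensor}
H^5(X_{\overline\Q},\Q_\ell(3))\simeq L\otimes V_\ell(E),
\end{equation}
where $g\in\G$ acts as $g\otimes1$ and $\sigma$ as $t_\sigma\otimes\sigma$.

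\smallskip
\noindent{\em Step 2: a congruence.}
Let $p$ be a large prime which is a square modulo 11, and let $a_p$ be the trace of Frobenius of $E$ at~$p$. The element $t:=\left(\begin{smallmatrix}p&0\\0&1\end{smallmatrix}\right)$ belongs to $\langle a\rangle\subset\G$. If $\mathrm{Fr}$ is the Frobenius endomorphism of $X_{\overline\F_p}$, the endomorphism $\Phi:=t^{-1}\circ\mathrm{Fr}$ commutes with~$\G$. Outside of degree 5, the cohomology of $X$ is spanned by Schubert classes. The Lefschetz formula and~\eqref{tensor} show that the number of fixed points of $\Phi$ is
$$N=1+p+2p^2+2p^3+p^4+p^5-10p^2a_p.$$
Modulo 11, this is also the number of points fixed by both $\Phi$ and~$c$. The eigenvalues of $c$ on the Pl\"ucker space are distinct, so its fixed points are the ten coordinate points. They all lie on $X$, they are fixed by $\mathrm{Fr}$, and $\langle a\rangle$ permutes them freely. Thus, modulo 11, we have $N\equiv10$ if $p\equiv1$, and $N\equiv0$ otherwise. In the second case, $1+p+p^2+p^3+p^4\equiv0$. In both cases, we find
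\begin{equation}\label{congruence}
a_p\equiv p^2+p^4\pmod{11}.
\end{equation}

\smallskip
\noindent{\em Step 3: conclusion.}
Let $k:=\Q(\sqrt{-11})$. By~\eqref{congruence} and the theorems of Chebotarev and Brauer--Nesbitt, the semisimplification of the $\Gal(\overline\Q/k)$-module $E[11]$ is $\chi^2\oplus\chi^4$. These two characters are distinct and invariant under conjugation by $\Gal(\overline\Q/\Q)$. A line in $E[11]$ which is stable under $\Gal(\overline\Q/k)$ is determined by its character, hence is stable under $\Gal(\overline\Q/\Q)$. So $E$ has a rational isogeny of degree~11.

The modular curve $Y_0(11)$ has exactly three rational points, with $j$-invariants $-2^{15}$, $-11^2$, and $-11\cdot131^3$. The first curve has complex multiplication by the ring of integers of $k$; the other two are isogenous to each other and have no complex multiplication (\cite{bk,maz}). If $j(E)$ were $-2^{15}$, multiplication by $\sqrt{-11}$, which is defined over $k$, would identify $E[11]/E[\sqrt{-11}]$ with $E[\sqrt{-11}]$, and the two characters would be equal. The theorem follows.
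\end{proof}

\end{document}
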